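\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\LL{\langle\!\langle}
\def\RR{\rangle\!\rangle}
\def\Ds{\mathcal{D}}
\def\Bs{\mathcal{B}}
\def\Ns{\mathcal{N}}
\def\As{\mathcal{A}}
\def\Os{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The Centered Level Set Scheme for Mean Curvature Flow]
{Convergence of the Centered Difference Scheme for Level Set Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The level set equation of mean curvature flow is commonly solved by replacing
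every spatial derivative with a centered difference. This scheme is not
monotone, so the convergence theory for viscosity solutions does not apply to
it. We prove that the explicit centered scheme nevertheless converges locally
uniformly to the viscosity solution, in every dimension, for all Lipschitz
initial data, and for all times. We require a parabolic restriction on the time
step and the Evans--Spruck rule at nodes where the discrete gradient vanishes.
The regularization parameter may be zero. The variant that leaves such nodes
unchanged does not converge. In place of the maximum principle, the proof
compares the scheme with the discrete Laplacian in a norm of second differences.
\end{abstract}

\maketitle

\section{Introduction}

Many interfaces in materials science and image processing move by their mean
curvature, and they can pinch off or vanish in finite time. The level set method
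of Osher and Sethian~\cite{OS} follows the interfaces through such events by
representing them as level sets of a solution of
\begin{equation}\label{pde}
  U_t=\Delta U-\frac{\nabla U\cdot\nabla^2U\,\nabla U}{|\nabla U|^2}
  \quad\text{in }\R^d\times(0,\infty),\qquad U(\cdot,0)=U_0 .
\end{equation}
This equation is degenerate, and it is singular where $\nabla U=0$. It has a
unique global viscosity solution~\cite{CGG,ES,GGIS}, which in general is only
Lipschitz continuous.

The textbook discretization~\cite{OS,OF} replaces $\nabla U$ and $\nabla^2U$ by
the centered difference gradient $p$ and Hessian $H$ on a grid of width $h$. With
a time step $k$ and the regularization of~\cite{ES}, it reads
\begin{equation}\label{intro}
  u^{n+1}=u^n+k\Big(\tr H-\frac{p\cdot Hp}{|p|^2+\eps^2}\Big),
\end{equation}
where $\eps$ is zero or very small. In the plane this is a nine-point scheme.
The weights of the mixed differences have both signs, so the scheme is not
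monotone and the theorem of Barles and Souganidis~\cite{BS} does not apply. To
our knowledge, it has remained open whether \eqref{intro} converges to the
viscosity solution. Oberman~\cite{Ob} reported a computation as evidence that
centered differences do not converge.

Convergence has been proved for other methods. The monotone schemes of Crandall
and Lions~\cite{CL} (see also~\cite{De}) and of Oberman~\cite{Ob}, and the
semi-Lagrangian scheme of~\cite{CFF}, use stencils that grow as the grid is
refined. The results for the thresholding algorithm in~\cite{BG,Ev} also rest on
monotonicity. For finite element methods, the error estimates surveyed
in~\cite{DDE} treat the regularized equation and require the mesh to be fine in
relation to $\eps$. None of these results covers \eqref{intro}.

Our approach comes from the analysis of the force-based quasicontinuum method by
Luskin and Ortner~\cite{LO}. Their operator takes each of its rows from one of two
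constant coefficient operators, and it is neither symmetric nor positive
definite. They precondition it with the discrete Laplacian and measure the
iteration matrix in a norm of second differences. This norm can be estimated row
by row, however the rows were selected~\cite[Section~6.1]{LO}. The operator
in~\eqref{intro} has the same structure, since each row is a constant
coefficient operator selected by the direction of $p$. We make the same
comparison in $\ell^2$ rather than $\ell^\infty$, and we then localize it with
weights.

Section~\ref{sec:model} defines the scheme and states the convergence result,
Theorem~\ref{th:main}. It also shows that convergence fails if nodes with $p=0$
are left unchanged.

In Section~\ref{sec:stab}, we compare the scheme with the discrete Laplacian and
obtain a weighted inequality for the Dirichlet energy. The $L^2$ form of this
comparison goes back to Cordes~\cite{Co} and to the Miranda--Talenti
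estimate~\cite{Ta}. Related identities are used for finite element methods
in~\cite{SS}, for the $2$-Hessian equation in~\cite{FOS}, and for the
$p$-Laplacian in~\cite{DPZZ}.

In Section~\ref{sec:gauss}, we take Huisken's backward heat kernel~\cite{Hu} as
the weight and obtain a H\"older estimate that is uniform in $h$ and $\eps$.

In Section~\ref{sec:level}, we let the weight depend on the discrete solution and
show that the energy satisfies an inequality of Brakke type~\cite{Br} in the
limit. We cannot exclude that grid-scale oscillations carry part of the energy,
but we find that this part obeys the same inequality.

In Section~\ref{sec:conv}, we deduce that every limit is a viscosity solution.
This step adapts the argument by which Ilmanen~\cite{Il} showed that Brakke flows
avoid smooth flows.

\section{The Level Set Equation and Its Centered Approximation}
\label{sec:model}

\subsection{Difference operators and norms}
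Let $d\ge2$ and $t_n=nk$. For a function $w$ on $h\Z^d$ and a sign $\sigma=\pm1$,
we set
\[
  D_i^\sigma w(x)=\frac{w(x+\sigma he_i)-w(x)}{\sigma h},\qquad
  D_i=\tfrac12(D_i^++D_i^-),\qquad D_{ii}=D_i^+D_i^-,
\]
so that $D_i^\sigma=D_i+\frac{\sigma h}{2}D_{ii}$. The discrete Laplacian is
$\Delta_h=\sum_iD_{ii}$. We write $\avg$ for the mean over all signs that occur
in an expression, and we define
\[
  [f,g]_i=\avg D_i^\sigma f\,D_i^\sigma g
  =D_if\,D_ig+\tfrac{h^2}{4}D_{ii}f\,D_{ii}g .
\]
Sums over space and over space-time are denoted by
\[
  \<f\>=h^d\sum_x f(x),\qquad \LL f\RR=k\sum_n\<f^n\>,
\]
with a subscript if the sum is restricted to a set. The product rule and
summation by parts take the form
\begin{align}
  D_{ii}(fg)&=fD_{ii}g+gD_{ii}f+2[f,g]_i, \label{prod}\\
  \<fg\,D_{ii}w\>&=-\big\<f[g,w]_i+g[f,w]_i\big\>. \label{sbp}
\end{align}
In every use of \eqref{sbp}, one factor decays rapidly and the others grow at
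most linearly. For a symmetric matrix $X$, we let $|X|$ be its Frobenius norm and
put $X^\sharp=(\tr X)I-X$. Thus
$X^\sharp:Y=\sum_{i\ne j}(X_{ii}Y_{jj}-X_{ij}Y_{ij})$, where $\sum_{i\neq j}$
always runs over ordered pairs.

The centered gradient and Hessian of a grid function $u$ are
\[
  p_i=D_iu,\qquad H_{ii}=D_{ii}u,\qquad H_{ij}=D_iD_ju\quad(i\ne j).
\]
Its energy tensor and energy density are
\[
  Q=p\otimes p+\tfrac14\diag(\xi_i^2),\qquad \rho=\tr Q,
  \qquad\text{where }\xi_i=hH_{ii}.
\]
Note that $Q$ is positive semidefinite and that $Q_{ii}=[u,u]_i$. For $i\ne j$,
we have
\begin{equation}\label{mixed}
  D_i^\sigma D_j^\tau u=H_{ij}+\sigma\omega_{ij}+\tau\omega_{ji}+\sigma\tau\gamma_{ij},
\end{equation}
with $\omega_{ij}=\frac12D_j\xi_i$ and $\gamma_{ij}=\frac{h^2}{4}D_{ii}D_{jj}u$.
The total variance of these mixed differences is
\[
  V=\sum_{i\ne j}\big(\avg(D_i^\sigma D_j^\tau u)^2-H_{ij}^2\big)
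   =\sum_{i\ne j}\big(2\omega_{ij}^2+\gamma_{ij}^2\big).
\]
To bound error terms, we use the local maxima
\[
  g_i(x)=\max_{|y-x|_\infty\le2h}|D_i^+u(y)|,\qquad G=1+\max_i g_i .
\]

\subsection{The level set equation}
A continuous function $U$ is a \emph{viscosity subsolution} of the equation
in~\eqref{pde} if the following holds. Whenever $\zeta$ is smooth and $U-\zeta$
has a strict local maximum at a point $(x_0,t_0)$ with $t_0>0$, there is a unit
vector $z$ such that
\begin{equation}\label{visc}
  \nabla\zeta\in\R z\quad\text{and}\quad
  \zeta_t\le z\cdot(\nabla^2\zeta)^\sharp z\qquad\text{at }(x_0,t_0).
\end{equation}
It is a \emph{viscosity solution} if $U$ and $-U$ are both subsolutions.

We will use the following result from~\cite{CGG,ES,GGIS}. If $U_0$ is Lipschitz
continuous, then \eqref{pde} has exactly one viscosity solution that is uniformly
continuous on $\R^d\times[0,T]$ for every $T$.

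\subsection{The centered scheme}
Let $\eps\ge0$ and $u^0=U_0$ on $h\Z^d$. We consider the scheme
\begin{equation}\label{scheme}
  u^{n+1}=u^n+kv^n,\qquad v=\tr H-\beta\,\nu\cdot H\nu,
\end{equation}
where $p$, $H$, and $v=v^n$ are computed from $u=u^n$. At each node and each step,
the unit vector $\nu$ and the number $\beta\in[0,1]$ may be chosen in any way such
that
\begin{equation}\label{rule}
  p=|p|\nu\qquad\text{and}\qquad(1-\beta)|p|^2\le\eps^2 .
\end{equation}
The choice $\beta=|p|^2/(|p|^2+\eps^2)$ gives \eqref{intro}. For $\eps=0$, we
obtain the unregularized scheme wherever $p\ne0$. Where $p=0$, any value
$(I-q\otimes q):H$ with $|q|\le1$ is allowed, for example $\Delta_hu$. This is the
rule that Evans and Spruck~\cite{ES} use to define weak solutions.

Let $u_h$ be the interpolant of $(u^n)$ that is multilinear on each grid cell and
linear on each time step.

\begin{theorem}\label{th:main}
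Let $d\ge2$, let $U_0$ be Lipschitz continuous on $\R^d$, and fix
$\lambda_0<1/(4d^2)$. If $h\to0$ and $\eps\to0$ with $k\le\lambda_0h^2$, then
$u_h$ converges to the viscosity solution $U$ of \eqref{pde}, locally uniformly
on $\R^d\times[0,\infty)$.
\end{theorem}

No relation between $\eps$ and $h$ is required, and $\eps=0$ is allowed. The level
sets of $U$ may become singular or develop an interior. The next result shows that
the treatment of nodes with $p=0$ cannot be arbitrary.

\begin{proposition}\label{th:frozen}
Let $U_0=\min(|x|^2,1)$, and replace $v$ in \eqref{scheme} by
\[
  v=\frac{|p|^2\tr H-p\cdot Hp}{|p|^2+\eps^2},\qquad\text{with } v=0 \text{ if } p=0 .
\]
Then, for all $h$, $k$, and $\eps$, we have $u_h(0,t)=0$, whereas
$U(0,t)=\min(2(d-1)t,1)$.
\end{proposition}
\begin{proof}
The update commutes with the reflections $x_i\mapsto-x_i$. Hence every $u^n$ is
even in each variable, and $p=0$ at the origin. On the other hand,
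$|x|^2+2(d-1)t$ solves the equation in \eqref{pde}, and viscosity solutions are
preserved by composition with continuous nondecreasing
functions~\cite{CGG,ES}.
\end{proof}

From now on, we assume the hypotheses of Theorem~\ref{th:main} and put
$\theta=1-4d^2\lambda_0>0$.

\section{Stability of the Centered Operator}
\label{sec:stab}

The scheme differs from the discrete Laplacian by $b=\tr H-v$. We split the
Hessian as
\[
  H=a\,\nu\otimes\nu+K,\qquad a=\nu\cdot H\nu,
\]
so that $b=\beta a$ and $\nu\cdot K\nu=0$. We then define
\[
  \Lambda=|H|^2-b^2=|K|^2+(1-\beta^2)a^2,\qquad \Ds=\Lambda+V .
\]
The quantity $\Ds$ is the dissipation of the scheme. It gives no control of $a$
where $\beta=1$, which reflects the degeneracy of \eqref{pde}.

\begin{lemma}\label{th:alg}
At every node,
\begin{gather}
  2v\tr H=v^2+\Lambda+H^\sharp:H, \label{cordes}\\
  v^2\le d\Lambda,\qquad 2|K\nu|^2\le\Lambda,\qquad
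  |bp-Hp+Kp|\le\eps\sqrt\Lambda. \label{alg}
\end{gather}
\end{lemma}
\begin{proof}
We have $2v\tr H=v^2+(\tr H)^2-b^2$ and $H^\sharp:H=(\tr H)^2-|H|^2$, which gives
\eqref{cordes}. Since $\nu\cdot K\nu=0$, we have $(\tr K)^2\le(d-1)|K|^2$ and
$2|K\nu|^2\le|K|^2$. The bound for $v=\tr K+(1-\beta)a$ follows from the
Cauchy--Schwarz inequality. Finally, $bp-Hp+Kp=-(1-\beta)ap$, and we use
\eqref{rule} together with $(1-\beta)a^2\le\Lambda$.
\end{proof}

In the continuum, the last term in \eqref{cordes} is a divergence. On the grid, it
is a divergence plus the nonnegative term $V$.

\begin{lemma}\label{th:mt}
If the grid function $W$ decays rapidly, then
\begin{equation}\label{mt}
  \<W\,H^\sharp:H\>=\<WV\>-\sum_{i\ne j}\big\<H_{jj}[W,u]_i+\tfrac12Q_{jj}D_{ii}W\big\>.
\end{equation}
Moreover, for $i\ne j$,
\begin{equation}\label{mt2}
  \<H_{jj}[W,u]_i\>=\big\<\tfrac12Q_{jj}D_{ii}W
  -\avg(D_i^\sigma D_j^\tau W)\,D_i^\sigma u\,D_j^\tau u\big\>.
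\end{equation}
\end{lemma}
\begin{proof}
By \eqref{sbp}, $\<WH_{jj}H_{ii}\>=-\<H_{jj}[W,u]_i+W[H_{jj},u]_i\>$. Applying
\eqref{prod} to $(D_i^\sigma u)^2$, we find
\[
  [H_{jj},u]_i=\tfrac12D_{jj}Q_{ii}-\avg(D_i^\sigma D_j^\tau u)^2 .
\]
We move $D_{jj}$ onto $W$ and sum over $i\ne j$ to obtain \eqref{mt}.

Next, we apply \eqref{sbp} in the direction $j$ to
$\<D_i^\sigma W\,D_i^\sigma u\,D_{jj}u\>$ and average over $\sigma$. This produces
the last term in \eqref{mt2} and the term $-\avg\<q[q,W]_i\>$, where
$q=D_j^\tau u$. By \eqref{sbp} again, $-\<q[q,W]_i\>=\frac12\<q^2D_{ii}W\>$.
\end{proof}

\begin{remark}
Freeze $\beta$ and $\nu$, and let $L$ be the linear operator $u\mapsto v$. For
finitely supported $u$, the identity \eqref{mt} with $W=1$ gives
\[
  \<(\Delta_hu-Lu)^2\>=\<(\Delta_hu)^2\>-\<\Ds\>.
\]
Thus the Laplacian-preconditioned iteration matrix $I-\Delta_h^{-1}L$ does not
increase the norm $\<(\Delta_hu)^2\>^{1/2}$, whatever rows $L$ has. This is the
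counterpart of the estimate in~\cite[Section~6.1]{LO}. The following proposition
is its weighted form.
\end{remark}

\begin{proposition}\label{th:energy}
Let $W\ge0$ decay rapidly, and let $\lambda=k/h^2$. Then, with all quantities
without a superscript taken at step $n$,
\begin{equation}\label{energy}
\begin{split}
  &k^{-1}\<W(\rho^{n+1}-\rho^n)\>+\big\<W\big((1-4d\lambda)v^2+\Ds\big)\big\>\\
  &\quad\le\Big\<\sum_i[W,u]_i\,(\tr H-H_{ii}-2v)
   +\tfrac12\sum_{i\ne j}Q_{jj}D_{ii}W+kv^2\Delta_hW\Big\>.
\end{split}
\end{equation}
\end{proposition}
\begin{proof}
We have $\rho^{n+1}-\rho^n=\sum_i\big(2k[u,v]_i+k^2[v,v]_i\big)$. By \eqref{sbp},
\[
  2\sum_i\<W[u,v]_i\>=-\<2Wv\tr H\>-2\sum_i\<v[W,u]_i\>,
\]
and we rewrite the first term on the right by \eqref{cordes} and \eqref{mt}. For
the quadratic term, the inequality $(f-g)^2\le2f^2+2g^2$ gives
$h^2\<W[v,v]_i\>\le\<(4W+h^2D_{ii}W)v^2\>$.
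\end{proof}

\section{Gaussian Weights ($W=\Phi$): H\"older Continuity}
\label{sec:gauss}

We first use \eqref{energy} to show that the energy cannot concentrate on sets
smaller than a hypersurface. Constants denoted by $C$, $c$, or $h_0$ may depend on
$d$, $\lambda_0$, the Lipschitz constant of $U_0$, and a final time $T$. They do not
depend on $h$, $k$, $\eps$, $\beta$, or $\nu$.

\begin{theorem}\label{th:morrey}
If $h\le h_0$, then for all $y\in\R^d$, $h\le r\le1$, and $t_n\le T$,
\begin{equation}\label{morrey}
  \<(G^n)^2\>_{B_r(y)}\le Cr^{d-1}\qquad\text{and}\qquad
  \LL\Ds\RR_{B_1(y)\times[0,T]}\le C.
\end{equation}
In particular, $G^n\le Ch^{-1/2}$.
\end{theorem}
\begin{proof}
Let $R\ge1$ be a number to be chosen, and suppose that $Rh\le1$. Let $\Theta$ be
the supremum of $r^{1-d}\<(G^n)^2\>_{B_r(y)}$ over $y\in\R^d$, $t_n\le T$, and
$Rh\le r\le\sqrt{T+1}$. It is finite, since $|v|\le CG/h$ and there are finitely
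many steps.

Fix $y$, a time $t_m\le T$, and $r\in[Rh,1]$. The kernel
\[
  \Phi(x,t)=s^{-(d-1)/2}e^{-|x-y|^2/4s},\qquad s=r^2+t_m-t,
\]
satisfies the matrix identity
\begin{equation}\label{huisken}
  \Phi_tI+(\nabla^2\Phi)^\sharp+\Phi^{-1}\nabla\Phi\otimes\nabla\Phi=0 .
\end{equation}
For $n<m$, we take $W=\Phi(\cdot,t_{n+1})$ in \eqref{energy}. Let $|\cdot|_*$
denote the supremum over $B_{2h}(x)\times[t_n,t_{n+1}]$. By \eqref{mt2}, Taylor's
theorem, and $k|v|\le ChG$, the right-hand side of \eqref{energy} equals
\[
  \big\<(\nabla^2W)^\sharp:Q-2v\,p\cdot\nabla W
  +O\big(h|\nabla^3\Phi|_*G^2+h|\nabla^2\Phi|_*G|v|\big)\big\>.
\]
Since $p\otimes p\le Q$, we have
\[
  -2v\,p\cdot\nabla W\le Wv^2+W^{-1}(\nabla W\otimes\nabla W):Q .
\]
After $Wv^2$ is moved to the left, the dissipation that remains there is
$W(\Ds-4d\lambda v^2)\ge\theta W\Ds$, by \eqref{alg}. We use half of it to absorb
the error term that contains $|v|$. We then add
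$k^{-1}\<(\Phi^{n+1}-\Phi^n)\rho^n\>$ to both sides. The leading terms cancel by
\eqref{huisken}, and we are left with
\begin{multline*}
  k^{-1}\big(\<\Phi^{n+1}\rho^{n+1}\>-\<\Phi^n\rho^n\>\big)
  +\tfrac\theta2\<\Phi^{n+1}\Ds^n\>\\
  \le C\big\<\big(h|\nabla^3\Phi|_*+h^2W^{-1}|\nabla^2\Phi|_*^2
  +k|\Phi_{tt}|_*\big)G^2\big\>.
\end{multline*}
Let $s$ take its value at $t_{n+1}$. Since $k\le h^2\le s$, the coefficient of
$G^2$ is at most $Chs^{-3/2}s^{-(d-1)/2}e^{-|x-y|^2/16s}$. Covering $\R^d$ by balls
of radius $\sqrt s$, we see that the right-hand side is at most $Chs^{-3/2}\Theta$.

We now sum over $n<m$. We have $k\sum_ns^{-3/2}\le C/r$, and
$\<\Phi^0\rho^0\>\le C$ because $U_0$ is Lipschitz. Therefore
\begin{equation}\label{mono}
  \<\Phi^m\rho^m\>+\tfrac\theta2\,k\sum_{n<m}\<\Phi^{n+1}\Ds^n\>\le C+C\Theta/R,
\end{equation}
with $C$ independent of $R$. The first term bounds
$r^{1-d}\<(G^m)^2\>_{B_r(y)}$ up to constants, and radii larger than one are
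handled by covering. Hence $\Theta\le C+C\Theta/R$, and fixing $R$ large gives
$\Theta\le C$. Radii $r\in[h,Rh]$ are handled by enlarging the ball. The bound for
$\Ds$ follows from \eqref{mono} with $r=1$, since $T$ is arbitrary.
\end{proof}

\begin{corollary}\label{th:holder}
If $h\le h_0$, $|x-x'|\le1$, $t,t'\in[0,T]$, and $|t-t'|\le1$, then
\[
  |u_h(x,t)-u_h(x',t')|\le C\big(|x-x'|^{1/2}+|t-t'|^{1/(2d+2)}\big).
\]
\end{corollary}
\begin{proof}
By Theorem~\ref{th:morrey}, $\int_{B_r(y)}|\nabla u_h|^2\le Cr^{d-1}$ for all
$r\le1$. For $r<h$, this follows from the bound on $G$. Morrey's
lemma~\cite[Theorem~7.19]{GT} now gives the estimate in $x$. Since $v^2\le d\Ds$,
the mean of $u_h$ over $B_r(x)$ changes by at most $C|t-t'|^{1/2}r^{-d/2}$ between
the two times. We choose $r=|t-t'|^{1/(d+1)}$.
\end{proof}

\section{Level-Dependent Weights ($W=\phi\,\psi(u)$): A Brakke Inequality}
\label{sec:level}

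To follow individual level sets, we let the weight depend on $u$. Throughout this
section,
\[
  0\le\phi\in C_c^3(\R^d\times(0,\infty))\qquad\text{and}\qquad
  0\le\psi\in C_c^\infty(\R)
\]
are fixed, and constants may depend on them. We abbreviate $\psi(u)$ to $\psi$ and
$\partial_i\phi$ to $\phi_i$. The symbol $o(1)$ refers to the limit in
Theorem~\ref{th:main}.

The chain rule does not hold on the grid, and we have no bound for $H$ other than
$h|H|\le CG$. We will show that the resulting errors are bounded by the product of
the two quantities
\[
  \Bs=G+\max_{|y-x|_\infty\le h}\sqrt{\Ds(y)},\qquad
  \Ns=hMG+h^{1/2}\max_{i\ne j}g_ig_j+(h^{1/2}+\eps)\Bs ,
\]
where $M(x)$ is the maximum of $|D_i^+D_j^+u(y)|$ over $i\ne j$ and
$|y-x|_\infty\le h$.

\begin{lemma}\label{th:small}
On every bounded subset of $\R^d\times[0,\infty)$, we have
\[
  \LL\Bs^2\RR\le C\qquad\text{and}\qquad\LL\Ns^2\RR\le C(h^{1/3}+\eps^2).
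\]
\end{lemma}

The next lemma contains an energy inequality and a first variation formula. Both
involve the flux
\[
  J=Kp+Z,\qquad Z_i=\tfrac12\sum_{j\ne i}\xi_j\omega_{ji},
\]
in which $Z$ is the contribution of grid-scale oscillations. We prove
Lemmas~\ref{th:small} and~\ref{th:two} in Appendices~\ref{app:small}
and~\ref{app:two}.

\begin{lemma}\label{th:two}
We have
\begin{align}
  \LL\psi\phi\,(\theta v^2+\Ds)\RR
  &\le\LL\psi\,\big(\phi_t\rho-\nabla\phi\cdot(vp+J)\big)\RR+o(1), \label{two1}\\
  \LL\psi\,\nabla\phi\cdot(vp-J)\RR
  &=\LL\psi\,(\nabla^2\phi)^\sharp:Q\RR+o(1). \label{two2}
\end{align}
\end{lemma}

We combine these two relations so as to eliminate the term $v\,p\cdot\nabla\phi$.
Let
\[
  \As[\phi]=\phi_tI-(\nabla^2\phi)^\sharp
  +\frac{(\nabla\phi\otimes\nabla\phi)^\sharp}{2\phi},
\]
where the last term is zero at points with $\phi=0$.

\begin{proposition}\label{th:brakke}
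We have $\theta\LL\psi\phi\,v^2\RR\le\LL\psi\,\As[\phi]:Q\RR+o(1)$.
\end{proposition}
\begin{proof}
By \eqref{two2}, the right-hand side of \eqref{two1} equals
\[
  \LL\psi\,\big(\phi_t\rho-(\nabla^2\phi)^\sharp:Q-2\nabla\phi\cdot J\big)\RR+o(1).
\]
Where $\phi=0$, we also have $\nabla\phi=0$. Elsewhere, we use that $K\nu$ is
orthogonal to $\nu$ and obtain
\begin{align*}
  2|\nabla\phi\cdot Kp|&\le2\phi|K\nu|^2
  +\frac{|p|^2|\nabla\phi|^2-(p\cdot\nabla\phi)^2}{2\phi},\\
  2|\nabla\phi\cdot Z|&\le\sum_{i\ne j}\Big(2\phi\,\omega_{ji}^2
  +\frac{\phi_i^2\xi_j^2}{8\phi}\Big).
\end{align*}
By \eqref{alg} and the definitions of $V$ and $Q$, the sum of these bounds is at
most $\phi\Ds+(\nabla\phi\otimes\nabla\phi)^\sharp:Q/(2\phi)$. The term $\phi\Ds$
cancels against the left-hand side of \eqref{two1}.
\end{proof}

\section{Convergence to the Viscosity Solution}
\label{sec:conv}

\begin{proof}[Proof of Theorem~\ref{th:main}]
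By Corollary~\ref{th:holder}, every sequence of interpolants $u_h$ has a
subsequence that converges locally uniformly. The limit $\bar U$ is uniformly
continuous on $\R^d\times[0,T]$ for every $T$, and $\bar U(\cdot,0)=U_0$. By
uniqueness, it suffices to show that $\bar U$ is a viscosity solution. Since
$-u^n$ also solves a scheme of the form \eqref{scheme}--\eqref{rule}, we need only
show that $\bar U$ is a subsolution.

Suppose that $\bar U-\zeta$ has a strict local maximum at $(x_0,t_0)$, where
$t_0>0$, and that \eqref{visc} fails for every unit vector $z$. We may assume that
$\bar U=\zeta=c_*$ at $(x_0,t_0)$. At this point, the matrix
\[
  S=\zeta_tI-(\nabla^2\zeta)^\sharp
\]
is positive definite on the kernel of the positive semidefinite matrix
$(\nabla\zeta\otimes\nabla\zeta)^\sharp$. Hence there are constants $\mu,c_0>0$ and
a ball $\Os$ around $(x_0,t_0)$, with closure in $\{t>0\}$, such that
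\[
  S+\mu(\nabla\zeta\otimes\nabla\zeta)^\sharp\ge c_0I
  \quad\text{and}\quad|\zeta-c_*|<\frac1{2\mu}\qquad\text{in }\Os .
\]
We also take $\Os$ so small that $\bar U<\zeta$ in
$\overline\Os\setminus\{(x_0,t_0)\}$. Let $\Os'$ be the concentric ball of half the
radius, and choose $0<\delta<1/(2\mu)$ such that $\bar U\le\zeta-3\delta$ in
$\Os\setminus\Os'$.

We apply Proposition~\ref{th:brakke} with
\[
  \phi=\chi\,\eta_+^4,\qquad \eta=c_*+\delta-\zeta,
\]
where $0\le\chi\in C_c^\infty(\Os)$ equals one on $\Os'$. We choose $\psi$ with
support in $(c_*-\delta,c_*+\delta)$ and with $\psi(c_*)>0$. At points of
$\Os\setminus\Os'$ with $\eta\ge0$, we have $\bar U\le c_*-2\delta$, so that
$\psi(u)=0$ for small $h$. At points with $\eta<0$, the function $\phi$ vanishes
locally. Thus only $\Os'$ contributes to the sums. There we have $\eta<1/\mu$,
and at points with $\eta>0$ we compute
\[
  \As[\phi]=-4\eta^3\big(S+\eta^{-1}(\nabla\zeta\otimes\nabla\zeta)^\sharp\big)
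  \le-4c_0\eta^3I .
\]
Since $Q\ge0$, it follows that
\[
  \LL\psi\,(\theta\eta_+^4v^2+4c_0\eta_+^3\rho)\RR_{\Os'}\to0 .
\]

Near $(x_0,t_0)$, both $\eta$ and $\psi(u)$ are bounded below by a positive
constant. Hence $\partial_tu_h$ and $\nabla u_h$ tend to zero in $L^2$ there, and
$\bar U$ is constant near $(x_0,t_0)$. It follows that $\zeta$ has a local minimum
at $(x_0,t_0)$, so that $\nabla\zeta=0$, $\zeta_t=0$, and $\nabla^2\zeta\ge0$ at
this point. Then \eqref{visc} holds for every $z$, which is a contradiction.
\end{proof}

\section*{Conclusion}

The explicit centered scheme for \eqref{pde} converges to the viscosity solution
in every dimension, although it has a fixed stencil and is not monotone. The
comparison with the discrete Laplacian in a norm of second differences holds for
any selection of rows, and it already gives uniform H\"older continuity. The
alignment of the rows with the discrete gradient is needed only to identify the
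limit.

We have not reproduced the computation in~\cite{Ob}. Theorem~\ref{th:main} shows
that, for the scheme \eqref{scheme} and the stated time steps, an error seen on a
fixed grid must disappear under refinement on bounded time intervals.
Proposition~\ref{th:frozen} shows that a closely related implementation does fail.

We do not obtain a rate of convergence, and we do not claim that the bound on
$k/h^2$ is sharp. The analysis includes periodic data. It does not cover other
boundary conditions, reinitialization, or anisotropic and forced flows.

\section{Appendix}

\subsection{Proof of Lemma~\ref{th:small}}
\label{app:small}
Let $\|\cdot\|$ denote the discrete space-time $L^2$ norm on a bounded set, which
we enlarge when necessary. The bound $\|\Bs\|\le C$ follows from \eqref{morrey}.

We first estimate the mixed differences. Let $w=\chi u$, where $\chi$ is a smooth
cutoff function in space. By Corollary~\ref{th:holder}, $u$ is uniformly bounded
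on bounded sets. For $i\ne j$, we have
$hD_{ii}D_j^+u=2(\omega_{ij}+\gamma_{ij})$, and $h$ times any second difference of
$u$ is bounded by $CG$. The Leibniz rule therefore gives
\[
  \|hD_{ii}D_j^+w\|+\|D_j^+w\|\le C .
\]
Let $\kappa_i$ be the modulus of the Fourier symbol of $D_i^+$. We have
$(\kappa_i\kappa_j)^2=(\kappa_i^2\kappa_j)\kappa_j$, and
$2\kappa_i\kappa_j\kappa_l\le\kappa_i^2\kappa_j+\kappa_l^2\kappa_j$ for three
distinct indices. Plancherel's theorem then shows that
\begin{equation}\label{mbound}
  \|M\|^2\le C/h\qquad\text{and}\qquad
  \|D_l^+D_i^+D_j^+u\|\le C/h\quad\text{for $i\ne j$ and all $l$}.
\end{equation}

We partition the grid into cubes $E$ of side $\ell\in h\Z$, with $\ell$ comparable
to $h^{2/3}$. Let $m$ be one of the finitely many translates of $D_i^+D_j^+u$ that
enter $M$, and let $\bar m$ be its mean over $E$. By Theorem~\ref{th:morrey} and
the discrete Poincar\'e inequality, at each time step,
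\[
  \<G^2m^2\>_E\le C\ell^{d-1}\bar m^2+\frac Ch\<(m-\bar m)^2\>_E
  \le\frac C\ell\<m^2\>_E+\frac{C\ell^2}{h}\sum_l\<(D_l^+m)^2\>_E .
\]
Summing over the cubes and time steps and using \eqref{mbound}, we obtain
$\|hMG\|^2\le C(h/\ell+\ell^2/h)\le Ch^{1/3}$.

Next, let $i\ne j$, and let $f$ and $g$ be translates of $D_i^+u$ and $D_j^+u$ that
enter $g_i$ and $g_j$. Let $\bar f$ be the mean of $f$ over the slices of $E$ on
which $x_i$ is constant, and define $\bar g$ in the same way with $x_j$.
Differences of $f$ within a slice are mixed differences of $u$. Hence
\[
  \|f-\bar f\|+\|g-\bar g\|\le C\ell\|M\| .
\]
The functions $\bar f$ and $\bar g$ depend on different variables, so that, by
\eqref{morrey},
\[
  \<\bar f^2\bar g^2\>_E=\ell^{-d}\<\bar f^2\>_E\<\bar g^2\>_E
  \le C\ell^{-1}\<f^2\>_E .
\]
All four functions are bounded by $Ch^{-1/2}$. We conclude that
\[
  h\|fg\|^2\le C\big(h/\ell+\ell^2\|M\|^2\big)\le Ch^{1/3},
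\]
which completes the proof. \qed

\subsection{Proof of Lemma~\ref{th:two}}
\label{app:two}
We write $f\approx g$ if $f-g$ vanishes outside a fixed bounded set and
$|f-g|\le C\Ns\Bs$. By Lemma~\ref{th:small}, this implies $\LL f-g\RR=o(1)$. We use
repeatedly that $hG^2\le C$, and therefore that
\begin{equation}\label{rules}
  hG\Bs\le C\Ns\qquad\text{and}\qquad hG\,g_ig_j\le C\Ns\quad(i\ne j).
\end{equation}

\medskip\noindent\emph{Step 1: Bounds for the Hessian.}
Let $i\ne j$. Since $H-K=a\,\nu\otimes\nu$ and $p=|p|\nu$, we have
\[
  H_{ii}p_j-H_{ij}p_i=K_{ii}p_j-K_{ij}p_i,\qquad
  |H_{ii}H_{jj}-H_{ij}^2|\le C|H||K| .
\]
With $|H_{ij}|\le M$ and $h|H|\le CG$, these relations give
\begin{equation}\label{tilt}
  |\xi_ip_j|+|\xi_i\xi_j|\le C\big(hMG+hG\sqrt\Lambda\big)\le C\Ns .
\end{equation}
For $z=e_i-\nu_i\nu$, a direct computation using $\nu\cdot K\nu=0$ shows that
$(aH-H^2)_{ii}=a\,z\cdot Kz-|Ke_i|^2$. We also have
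$a|z|^2=\sum_{j\ne i}(H_{jj}-K_{jj})$ and $|(b-a)H_{ii}|\le C\Lambda$. Hence
\begin{equation}\label{minor}
  \big|(bH-H^2)_{ii}\big|\le C\Big(\sqrt\Lambda\sum_{j\ne i}|H_{jj}|+\Lambda\Big).
\end{equation}

\medskip\noindent\emph{Step 2: Differences of $W$ and $Q$.}
Let $W=\phi\,\psi(u)$. By Taylor's theorem and $h^2G^3\le ChG$,
\[
  D_i^\sigma W=\psi\phi_i+\phi\psi'D_i^\sigma u
  +\tfrac{\sigma h}{2}\phi\psi''(D_i^\sigma u)^2+O(hG).
\]
It follows that $|D_i^\sigma W|\le CG$ and that
\begin{align}
  D_iW&=\psi\phi_i+\phi\big(\psi'+\tfrac h2\psi''\xi_i\big)p_i+O(hG), \label{W1}\\
  hD_{ii}W&=\phi\psi'\xi_i+O(hg_i^2+hG), \label{W2}\\
  [W,u]_i&=\psi\phi_ip_i+\phi\psi'Q_{ii}
  +\tfrac{h^2}{4}\phi\psi''D_i^-\big((D_i^+u)^3\big)+O(hG^2). \label{W3}
\end{align}
These expansions use only two derivatives of $\phi$, and they do not use its sign.
From \eqref{W2}, \eqref{rules}, and \eqref{tilt}, we obtain
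\begin{equation}\label{W4}
  h|D_{ii}W|\,(|p_j|+|\xi_j|)\le C\Ns\quad(i\ne j),\qquad
  h^2|D_{ii}W|\,\Bs\le C\Ns .
\end{equation}

Now let $i\ne j$ and $q=D_j^\tau u=p_j+\frac\tau2\xi_j$, so that
$Q_{jj}=\avg q^2$. By \eqref{mixed}, $D_iq=H_{ij}+\tau\omega_{ji}$ and
$hD_{ii}q=2(\omega_{ij}+\tau\gamma_{ij})$. Using
$D_i(q^2)=(2q+h^2D_{ii}q)D_iq$ and \eqref{prod}, we find
\begin{align}
  \tfrac12D_iQ_{jj}&=p_jH_{ij}+\tfrac12\xi_j\omega_{ji}+O\big(hM\sqrt V\big), \label{Q1}\\
  \tfrac12D_{ii}Q_{jj}&=H_{ij}^2+O\big(V+h^{-1}(|p_j|+|\xi_j|)\sqrt V\big). \label{Q2}
\end{align}

\medskip\noindent\emph{Step 3: The spatial terms in \eqref{energy}.}
We take $W=W^n=\phi(\cdot,t_n)\psi(u^n)$ in \eqref{energy}. By \eqref{W4},
$kv^2\Delta_hW\approx0$. We have $\tr H-v=b$ and
$\<Q_{jj}D_{ii}W\>=-\<[W,Q_{jj}]_i\>$. The rest of the right-hand side is therefore
$\<I_1+I_2\>$, where
\[
  I_1=\sum_i[W,u]_i(b-H_{ii})-\tfrac12\sum_{i\ne j}[W,Q_{jj}]_i,\qquad
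  I_2=-v\sum_i[W,u]_i .
\]
We expand the brackets in $I_1$ into their two terms and insert \eqref{Q1} and
\eqref{Q2}. With \eqref{W4}, this gives
\[
  I_1\approx\sum_iD_iW\,(bp-Hp-Z)_i+\frac{h^2}{4}\sum_iD_{ii}W\,(bH-H^2)_{ii}.
\]
The second sum is $\approx0$, by \eqref{minor} and \eqref{W4}. In the first sum,
\eqref{alg} allows us to replace $bp-Hp-Z$ by $-J$.

Next, we insert \eqref{W1}. Since $|J|\le CG\Bs$, the remainder $O(hG)$ contributes
a term $\approx0$. We have $|p_iZ_i|\le C\Ns\Bs$ by \eqref{tilt}, and $p\cdot Kp=0$.
If $l$ is an index for which $|\xi_l|$ is largest, then $p\cdot Kp=0$ and
\eqref{tilt} also give
\[
  \Big|h\sum_i\xi_ip_i(Kp)_i\Big|=\Big|h\sum_{i\ne l}(\xi_i-\xi_l)p_i(Kp)_i\Big|
  \le ChG\,\Ns\Bs .
\]
Thus
\begin{equation}\label{I1}
  I_1\approx-\psi\,\nabla\phi\cdot J .
\end{equation}

\medskip\noindent\emph{Step 4: The time differences.}
By \eqref{W3},
\[
  I_2\approx-\psi v\,p\cdot\nabla\phi-\phi\psi'v\rho+I_3,\qquad
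  I_3=-\frac{h^2}{4}\phi\psi''v\sum_iD_i^-\big((D_i^+u)^3\big).
\]
The term $I_3$ need not be small, but it is essentially a time difference. We sum
by parts. When the difference falls on $\phi\psi''$, the result is
$O(h^2G^4\Bs)\approx0$. Hence $\LL I_3\RR=\LL I_4\RR+o(1)$, where
\[
  I_4=\frac{h^2}{4}\phi\psi''\sum_i(D_i^+u)^3D_i^+v .
\]
Let $F=\frac{h^2}{16}\phi\psi''\sum_i(D_i^+u)^4$. Since $k|D_i^+v|\le CG$ and
$h|D_i^+v|\le C\Bs$, we have
\[
  k^{-1}(F^{n+1}-F^n)=I_4+O(h^2G^4\Bs+h^2G^2\Bs^2)\approx I_4 .
\]
The left-hand side sums to zero over $n$, because $\phi$ has compact support in
$\{t>0\}$. Therefore
\begin{equation}\label{I2}
  \LL I_2\RR=-\LL\psi v\,p\cdot\nabla\phi+\phi\psi'v\rho\RR+o(1).
\end{equation}

For the left-hand side of \eqref{energy}, we note that
\[
  k^{-1}(W^{n+1}-W^n)=\psi\phi_t+\phi\psi'v+O(h^2\Bs^2),\qquad
  \rho^{n+1}=\rho^n+O(hG\Bs),
\]
and that $\rho^{n+1}\le CG^2$. Summation by parts in time gives
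\begin{equation}\label{time}
  \sum_n\<W^n(\rho^{n+1}-\rho^n)\>=-\LL(\psi\phi_t+\phi\psi'v)\rho\RR+o(1).
\end{equation}
We multiply \eqref{energy} by $k$, sum over $n$, and insert
\eqref{I1}--\eqref{time}. The terms $\phi\psi'v\rho$ cancel. Since
$1-4d\lambda\ge\theta$, we obtain \eqref{two1}.

\medskip\noindent\emph{Step 5: The first variation.}
Let $i\ne j$ and $X=\phi_i\,\psi(u)$. The expansions \eqref{W1} and \eqref{W3}
apply to $X$ with $\phi_i$ in place of $\phi$. Together with \eqref{rules}, they
give
\[
  Q_{jj}D_iX\approx\psi\phi_{ii}Q_{jj}+\phi_i\psi'p_iQ_{jj},\qquad
  p_i[X,u]_j\approx\psi\phi_{ij}Q_{ij}+\phi_i\psi'p_iQ_{jj}.
\]
We insert these relations into the two exact identities
\[
  \<XD_iQ_{jj}+Q_{jj}D_iX\>=0,\qquad
  \<Xp_iH_{jj}+X[p_i,u]_j+p_i[X,u]_j\>=0,
\]
the second of which is \eqref{sbp}. We also use \eqref{Q1} and the identity
$[p_i,u]_j=p_jH_{ij}+\frac12\xi_j\omega_{ji}$. When we subtract the first identity
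from the second, the terms with $\psi'$ cancel, and we obtain
\[
  \LL\psi\phi_i\big(p_iH_{jj}-p_jH_{ij}-\tfrac12\xi_j\omega_{ji}\big)\RR
  =\LL\psi\,(\phi_{ii}Q_{jj}-\phi_{ij}Q_{ij})\RR+o(1).
\]
Summing over $i\ne j$ yields
\[
  \LL\psi\,\nabla\phi\cdot(H^\sharp p-Z)\RR=\LL\psi\,(\nabla^2\phi)^\sharp:Q\RR+o(1).
\]
Finally, $H^\sharp p=vp+bp-Hp=vp-Kp+O(\eps\sqrt\Lambda)$ by \eqref{alg}. This
proves \eqref{two2}. \qed

\end{document}
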